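\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hb}{\mathbb H}
\newcommand{\ve}{\varepsilon}
\newcommand{\tu}{\tilde u}
\newcommand{\bu}{\bar u}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Stable Allen--Cahn sections on the punctured plane]
{Classification of stable Allen--Cahn sections on the punctured plane:
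half-lines and triple junctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Allen--Cahn equation for sections of the nontrivial real line
bundle over the punctured plane, which models an interface near a prescribed
boundary point. Without any assumption on energy growth, we prove that there
are exactly two stable solutions up to rotation. One is the half-line solution
of Badran--del Pino--Guaraco. The other vanishes on three rays meeting at
$120$ degrees. This answers their uniqueness question in the negative, and
shows that the second order estimates for stable transition layers do not
extend to the prescribed boundary. We also prove that a solution of Morse
index $I$ has at most $2I+3$ ends.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The zero set of a real-valued solution of the Allen--Cahn equation separates
two phases, so it cannot approximate a minimal hypersurface with boundary.
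Fr\"ohlich--Struwe \cite{FS} and Guaraco--Lynch \cite{GL} removed this
restriction by taking as unknown a section of a real line bundle which is
twisted around the prescribed boundary. The model problem at the boundary is
then posed on the punctured plane. Badran--del Pino--Guaraco \cite{BPG}
constructed a stable solution of this problem whose nodal set is a half-line,
and raised the following questions in \cite[Section 1]{BPG}.
\begin{enumerate}[(a)]
\item Is the half-line solution the only stable solution?
\item Does every solution of finite Morse index have finitely many ends?
\item Do the second order estimates of Wang--Wei \cite{WW1,WW2} hold for
stable sections, uniformly up to the boundary points?
\end{enumerate}

In this paper we answer these questions. The answer to (b) is yes, and the
answer to (a) and (c) is no. There is exactly one further stable solution, and
it is a triple junction.

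\subsection{Setup and main results}
Let $W\in C^\infty(\R)$ be even, with
\begin{equation}\label{e.W}
W(\pm1)=W'(\pm1)=0,\quad W''(\pm1)=2,\quad
-W'(s)/s\ \text{ strictly decreasing on }(0,1].
\end{equation}
In particular $W'<0$ on $(0,1)$ and $W''(0)<0$. Up to a constant factor, this
class contains the potentials of \cite{BPG}. The model case is
$W(s)=(1-s^2)^2/4$.

Let $\R^2_*=\R^2\setminus\{0\}$. A \emph{section} of the nontrivial real line
bundle over $\R^2_*$ is a function $u(r,\theta)$ of the polar coordinates
$r>0$, $\theta\in\R$, such that
\[
u(r,\theta+2\pi)=-u(r,\theta).
\]
On a simply connected subset of $\R^2_*$ it is an ordinary function, defined
up to sign. A \emph{solution} is a smooth section satisfying
\begin{equation}\label{e.AC}
\Delta u=W'(u),\qquad |u|<1 .
\end{equation}
Its \emph{Morse index} $\ind(u)$ is the supremum of the dimensions of spaces of
Lipschitz sections, compactly supported in $\R^2_*$, on which
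\[
Q(\varphi)=\int_{\R^2_*}|\nabla\varphi|^2+W''(u)\varphi^2
\]
is negative definite. The solution is \emph{stable} if $\ind(u)=0$. Since a
point has zero capacity, nothing changes if the support of $\varphi$ is
allowed to reach the puncture.

For each odd $m\geq1$ there is a unique solution $U_m$ which is positive for
$0<\theta<2\pi/m$ and vanishes for $\theta\in(2\pi/m)\Z$; see Appendix
\ref{s.models}. The half-line solution of \cite{BPG} is $U_1$.

\begin{theorem}[Classification of stable sections]\label{t.main}
A solution $u$ of \eqref{e.AC} on $\R^2_*$ is stable if and only if
\[
u(r,\theta)=U_1(r,\theta-\theta_0)\qquad\text{or}\qquad
u(r,\theta)=U_3(r,\theta-\theta_0)
\]
for some $\theta_0\in\R$.
\end{theorem}

The proof begins with a description of the nodal set at infinity, for which
finite index is enough.

\begin{theorem}[Ends of sections with finite index]\label{t.ends}
Let $u$ be a solution on $\R^2_*$ with finite Morse index. Outside a large
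disc, its nodal set consists of $k$ disjoint curves, where $k$ is odd and
\[
k\leq2\ind(u)+3 .
\]
These curves are asymptotic to $k$ rays with pairwise distinct directions.
\end{theorem}

We next consider sections over the punctured unit disc which solve
\begin{equation}\label{e.ACeps}
\ve^2\Delta u=W'(u),\qquad |u|<1,\qquad\text{in }B_1\setminus\{0\}.
\end{equation}
Stability now refers to the energy
$E_\ve(u)=\int_{B_1}\frac\ve2|\nabla u|^2+\frac1\ve W(u)$. Strict stability
means that the first Dirichlet eigenvalue of the second variation is positive.

\begin{theorem}[Failure of boundary estimates]\label{t.failure}
There is $C=C(W)$ such that, for all $\ve,\delta\in(0,1)$, equation
\eqref{e.ACeps} has a strictly stable solution $u$ with the following
properties.
\begin{enumerate}[(i)]
\item $E_\ve(u)\leq C$, and $\nabla u\neq0$ on the nodal set.
\item Exactly one nodal arc issues from the puncture. Its unit tangent turns
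by at least $\pi/4$ along an initial piece of length at most $\delta$.
\end{enumerate}
\end{theorem}

Thus even a uniform modulus of continuity for the tangent fails at the
boundary. The triple junction is the only cause of this.

\begin{corollary}[Boundary behaviour of stable sections]\label{c.limit}
Let $u_n$ be stable solutions of \eqref{e.ACeps} with $\ve=\ve_n\to0$. After a
rotation and along a subsequence, one of the following holds.
\begin{enumerate}[(i)]
\item $u_n(\ve_n\,\cdot)\to U_1$ locally uniformly. One nodal arc of $u_n$
issues from the puncture and, followed until it reaches $\partial B_{1/4}$, it
converges in $C^1$ to a radius.
\item $u_n(\ve_n\,\cdot)\to U_3$ locally uniformly. The whole nodal set of
$u_n$ in $\bar B_{1/4}$ converges in Hausdorff distance to three radii meeting
at $120$ degrees.
\end{enumerate}
\end{corollary}

\begin{remark}
Adding variables on which the solution does not depend preserves stability.
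The negative answer to (c) therefore holds in every dimension, for a flat
boundary of codimension two. The classification is proved only in the plane.
We do not treat the further question in \cite{BPG} about solutions whose lift
to the double cover is monotone in one direction.
\end{remark}

\subsection{Comparison with the interior theory}
Real-valued stable solutions on $\R^2$ are one-dimensional \cite{GG,AC,Da},
and stable limit interfaces in the plane have no junctions \cite{To}. For
sections, stability does not provide a positive solution of the linearised
equation, and $|\nabla u|$ is not a section, so it cannot be used as a test
function. Moreover, $\nabla u$ may be unbounded at the puncture, and then
Modica's gradient bound fails. The arguments of the interior classification
are therefore unavailable.

The section $U_3$ is built by reflection, like the saddle solutions of
\cite{DFP,ACM}. The four-ended saddle is unstable \cite{Sch}, and its ground
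state is invariant under all its symmetries. No nonzero section is invariant
under rotation by $2\pi/3$, so the corresponding mode is absent for $U_3$.
Triple junctions were related to half-integer Aharonov--Bohm operators by
Noris--Terracini \cite{NT} in a linear setting. They also arise in a
different Allen--Cahn model, with a spanning condition and a free boundary, due
to Maggi--Novack--Restrepo \cite{MNR}.

Theorem \ref{t.ends} is the analogue of the main result of Wang--Wei
\cite{WW1}, and we use their curvature estimate. Counting nodal domains of
directional derivatives follows \cite{Da,WW1,Ma}. The balancing identities, and
the use of moving planes for solutions with several ends, are due to Gui
\cite{Gui1,Gui2}. Following the nodal line of $\partial_eu$ as $e$ rotates is
an idea of Cabr\'e--Chanillo \cite{CC}.

\subsection{Outline of the proof}
In Section \ref{s.count} we show that each derivative $\partial_eu$ has at most
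$\ind(u)+1$ nodal domains, although it may be singular at the puncture. This
bounds the number of ends. Section \ref{s.asymp} gives their asymptotics and
two balancing identities.

For a stable solution the nodal set of $\partial_eu$ is a single arc for every
$e$. In Section \ref{s.gauss} we deduce that $u$ has no critical points, and we
compare the winding of $\nabla u$ at the puncture and at infinity. It follows
that the nodal set of $u$ consists of one or three arcs from the puncture to
infinity.

In Section \ref{s.planes} we cut the plane along one of these arcs. The section
becomes a real-valued subsolution, to which moving planes apply until the line
touches the cut. Hopf's lemma excludes such a contact unless the arc is
straight. Section \ref{s.stable} shows that $U_3$ is stable, using one positive
Jacobi field for each of two symmetry classes. Theorem \ref{t.failure} and
Corollary \ref{c.limit} are proved in Section \ref{s.boundary}.

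\section{Basic definitions and notation}\label{s.basic}

We identify $\R^2$ with $\C$ and write $p=(x,y)$. The heteroclinic $\Hb$ is the
increasing solution of $\Hb''=W'(\Hb)$ with $\Hb(0)=0$ and
$\Hb(\pm\infty)=\pm1$. It satisfies $\Hb'=\sqrt{2W(\Hb)}$,
$|\Hb''|\leq C\Hb'$ and $1-|\Hb(t)|\leq Ce^{-\sqrt2|t|}$. We put
$\sigma_0=\int_\R(\Hb')^2$. A \emph{nodal domain} of a section $v$ is a
component of $\{v\neq0\}\subset\R^2_*$. Positive constants $c,C$ may change
from line to line.

\subsection{Expansion at the puncture}
The zero section has infinite index, because $W''(0)<0$. Let $u\not\equiv0$ be
a solution. Its lift $\tu(\zeta)=u(\zeta^2)$ is a bounded odd function with
\begin{equation}\label{e.lift}
\Delta\tu=4|\zeta|^2W'(\tu).
\end{equation}
The singularity at $\zeta=0$ is removable, so $\tu$ is smooth on $\C$. By
\cite{HW}, there are $a\in\C\setminus\{0\}$ and an odd integer $m$ such that
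\begin{equation}\label{e.order}
\tu(\zeta)=\im(a\zeta^m)+O(|\zeta|^{m+1}),
\end{equation}
and exactly $m$ nodal arcs of $u$ issue from the puncture. We call $m$ the
\emph{order} of $u$. For $e\in\mathbb S^1$,
\begin{equation}\label{e.deriv}
(\partial_eu)(\zeta^2)=\re\frac{e\,\partial_\zeta\tu}{\zeta}
=\frac m2\im(ae\zeta^{m-2})+O(|\zeta|^{m-1}).
\end{equation}
In particular $\partial_eu\not\equiv0$. Define
\[
V_e(\zeta)=
\begin{cases}
|\zeta|^2(\partial_eu)(\zeta^2)&\text{if }m=1,\\
(\partial_eu)(\zeta^2)&\text{if }m\geq3.
\end{cases}
\]
Then $V_e$ is smooth and odd on $\C$, and linear in $e$. Indeed, for $m=1$,
\begin{equation}\label{e.V1}
V_e=\re(e\bar\zeta\,\partial_\zeta\tu)=\tfrac12\im(ae\bar\zeta)+O(|\zeta|^2),
\end{equation}
and for $m\geq3$ it is a bounded solution of the linearisation of
\eqref{e.lift}. By interior estimates, $\nabla u$ is bounded outside every
neighbourhood of the puncture.

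\subsection{Interior results}
We use three known facts about real-valued solutions of $\Delta u=W'(u)$ with
$|u|\leq1$.
\begin{enumerate}[({I}1)]
\item A stable solution on $\R^2$ equals $\pm1$ or $\Hb(e\cdot p-s)$ for some
$e\in\mathbb S^1$, $s\in\R$ \cite{GG,AC,Da}.
\item There are $r_0$ and $C$, depending only on $W$, such that the following
holds. If $u$ is stable in $B_r(p)$, $r\geq r_0$ and $u(p)=0$, then
$\nabla u(p)\neq0$ and the nodal set has curvature at most $Cr^{-8/7}$ at $p$
\cite[Section 3]{WW1}.
\item If $u$ has no zeros in $B_r(p)$ and $r\geq1$, then
$1-|u(p)|+|\nabla u(p)|\leq Ce^{-cr}$. This follows by comparison with the
positive Dirichlet solution in a disc; see \cite{BCN}.
\end{enumerate}
In \cite{WW1}, the estimate behind (I2) is stated for stable solutions $u_\ve$
in $B_1$. If $|\nabla(\nabla u_\ve/|\nabla u_\ve|)|$ is uniformly bounded on
$\{|u_\ve|<1/2\}$, then it is $O(\ve^{1/7})$ on
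$\{|u_\ve|<1/2\}\cap B_{1/2}$. The point-picking argument of the same section,
which uses only stability in discs, supplies the assumed bound. Rescaling
gives (I2).

\subsection{A comparison principle}
Fix $b\in(0,1)$ such that $W''(s)\geq1$ for $b\leq|s|\leq1$. A
\emph{subsolution} is a continuous function $\psi\leq1$ with
$\Delta\psi\geq W'(\psi)$ in the sense of distributions.

\begin{lemma}\label{l.comparison}
Let $u$ be a real-valued solution and $\psi$ a subsolution in an open set
$\Omega\subset\R^2$, both continuous on $\bar\Omega$. If $\psi\leq u$ on
$\partial\Omega$ and on $\{u<b,\ \psi>-b\}$, then $\psi\leq u$ in $\Omega$.
\end{lemma}

\begin{proof}
Where $\psi>u$, both values lie in $[b,1]$ or both lie in $[-1,-b]$. Hence
$w=\psi-u$ satisfies $\Delta w\geq w$ in $\{w>0\}$. It is bounded there and
vanishes on the boundary. Comparison with $\eta(\cosh x+\cosh y)$, followed by
$\eta\to0$, shows that $\{w>0\}$ is empty.
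\end{proof}

\section{Nodal domains and the number of ends}\label{s.count}

In this section and the next, $u$ is a solution on $\R^2_*$ with finite index.
We first bound the number of its ends.

\begin{lemma}\label{l.courant}
For every $e\in\mathbb S^1$, the section $v=\partial_eu$ has at most
$\ind(u)+1$ nodal domains. Consequently $\{V_e\neq0\}$ has at most
$2\ind(u)+2$ components.
\end{lemma}

\begin{proof}
Let $D_0,\dots,D_N$ be distinct nodal domains. If $m\geq3$, then $v$ is
bounded. If $m=1$, then by \eqref{e.V1} only one nodal domain has the puncture
in its closure. In either case we can label the domains so that
$v_j=v\mathbf 1_{D_j}$ is bounded for $1\leq j\leq N$.

Choose logarithmic cut-offs $\eta_n$, compactly supported in $\R^2_*$, which
equal $1$ on $\{1/n\leq|p|\leq n\}$ and satisfy $\int|\nabla\eta_n|^2\to0$.
Testing $\Delta v=W''(u)v$ with $v_j\eta_n^2$ gives
\[
Q(\eta_nv_j,\eta_nv_l)=\delta_{jl}\int v_j^2|\nabla\eta_n|^2\longrightarrow0
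\qquad(1\leq j,l\leq N).
\]
The functionals $Q(v_j,\cdot)$, $1\leq j\leq N$, are linearly independent on
smooth compactly supported sections. Otherwise a nontrivial combination of the
$v_j$ would solve the linearised equation and vanish on $D_0$, contradicting
unique continuation. Choose such sections $\varphi_l$ with
$Q(v_j,\varphi_l)=\delta_{jl}$. For $\alpha\in\R^N$ and $n$ large,
\[
Q\Bigl(\sum_j\alpha_j(\eta_nv_j-t\varphi_j)\Bigr)
\leq\bigl(o(1)-2t+Ct^2\bigr)|\alpha|^2 .
\]
Taking $t>0$ small and then $n$ large gives $\ind(u)\geq N$. Each nodal domain
has two lifts, which proves the last assertion.
\end{proof}

A negative subspace of maximal dimension is supported in some disc, and $u$ is
stable outside that disc. Apply (I2) in $B_{|p|/2}(p)$. For $R_0$ large, the
nodal set in $\{|p|>R_0\}$ is smooth, and every unit speed nodal curve $\gamma$
in this region satisfies
\begin{equation}\label{e.convex}
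|\gamma''|\leq C|\gamma|^{-8/7},\qquad
(|\gamma|^2)''=2+2\gamma\cdot\gamma''\geq1 .
\end{equation}
As in \cite{WW1}, it follows that each component is unbounded and is tangent to
at most one circle centred at the origin.

Let $R>R_0$ be such that $\partial B_R$ is transverse to the nodal set, and let
$k$ be the number of zeros on $\partial B_R$. Antiperiodicity makes $k$ odd.
From each of these zeros, follow the nodal curve outwards. By \eqref{e.convex},
$|\gamma|$ increases and $|\gamma(s)|^2\geq R^2+s^2/2$. Thus $\gamma''$ is
integrable and $\gamma'$ has a limit. In polar coordinates we obtain ordered
graphs
\[
\theta=\vartheta_j(r),\quad r\geq R,\qquad
\vartheta_j<\vartheta_{j+1},\qquad \vartheta_{j+k}=\vartheta_j+2\pi
\qquad(j\in\Z),
\]
with $\vartheta_j(r)\to\theta_j$ and with unit tangents converging to
$\tau_j=e^{i\theta_j}$. The sign of $\partial_\theta u$ alternates from one
graph to the next. After shifting the index,
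\begin{equation}\label{e.normal}
\frac{\nabla u}{|\nabla u|}\longrightarrow(-1)^ji\tau_j
\qquad\text{along }\theta=\vartheta_j(r),\ r\to\infty .
\end{equation}

\begin{proposition}\label{p.count}
We have $k\leq2\ind(u)+3$. For $R$ large, these $k$ curves make up the whole
nodal set outside $B_R$.
\end{proposition}

\begin{proof}
Assume $k\geq3$, and choose $e$ with $e\cdot i\tau_j\neq0$ for all $j$. The
graphs with $1\leq j\leq2k$ are cyclically ordered curves in the $\zeta$-plane.
Far out on the $j$th one, $V_e$ has the sign of $(-1)^je\cdot i\tau_j$. The
factor $e\cdot i\tau_j$ changes sign at most four times around this cycle.
Hence we can select an even number $N\geq2k-4$ of tails on which the sign of
$V_e$ alternates.

Group these tails according to the component of $\{V_e\neq0\}$ containing
them. By the Jordan curve theorem, no two groups interlace. We claim that there
are at least $N/2+1$ groups. This is clear for $N=2$. In general, some group
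consists of consecutive tails, and so of a single tail. Removing that tail and
one neighbour leaves $N-2$ alternating tails and at least one group fewer, and
the claim follows by induction.

Lemma \ref{l.courant} now gives $k-1\leq2\ind(u)+2$. This holds for every
transverse circle. Every nodal component in $\{|p|>R_0\}$ meets all large
circles, so there are finitely many components. It remains to take $R$ larger
than the distance from the origin to each of them.
\end{proof}

From now on $R$ is chosen in this way, and the $k$ curves are called the
\emph{ends} of $u$.

\section{Asymptotics and balancing of the ends}\label{s.asymp}

In this section we complete the proof of Theorem \ref{t.ends}.

\begin{proposition}\label{p.asymp}
The directions $\tau_1,\dots,\tau_k$ are pairwise distinct. There are points
$p_j$ such that the $j$th end is asymptotic to the ray $p_j+\R_+\tau_j$ and
\begin{equation}\label{e.asymp}
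u(p_j+s\tau_j+p)\longrightarrow\pm\Hb(i\tau_j\cdot p)
\qquad\text{in }C^1_{\rm loc}(\R^2)\text{ as }s\to\infty .
\end{equation}
Moreover,
\begin{equation}\label{e.balance}
\sum_{j=1}^k(ip_j)\cdot\tau_j=0,\qquad\text{and}\qquad
\sum_{j=1}^k\tau_j=0\ \text{ if }m\geq3 .
\end{equation}
\end{proposition}

Rotate so that some end has direction $e_1$. Choose $\omega\in(0,1)$ such that
$e_1$ is the only end direction in $\{|y|\leq2\omega x\}$, and let
\[
\Omega=\{x>x_0,\ |y|<\omega x\}
\]
with $x_0$ large. We regard $u$ as a function on $\{x>0\}$. Its zeros in
$\Omega$ satisfy $|y|=o(x)$.

\begin{lemma}\label{l.strip}
The zeros of $u$ in $\Omega$ lie in a strip $\{|y|\leq C\}$.
\end{lemma}

\begin{proof}
By symmetry it suffices to bound $y$ from above. Choose the sign of $u$ so that
$u>0$ on the upper edge of $\Omega$. By (I3), $u\geq1-Ce^{-cx}$ there.

We use a barrier of Fife--McLeod type \cite{FM}. Fix
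$0<\beta<\min\{c,\omega,1/2\}$, and then $K$ such that
$\frac12K\beta^2\Hb'+W''(\Hb)\geq1$ on $\R$. For small $\delta>0$ and
$h\geq0$, set
\[
\psi_h=\Hb(t)-e^{-\beta x},\qquad
t=\frac{y-\delta x}{\sqrt{1+\delta^2}}-h+Ke^{-\beta x}.
\]
Then $\Delta t=K\beta^2e^{-\beta x}$ and
$0\leq|\nabla t|^2-1\leq K\beta e^{-\beta x}(2\delta+K\beta e^{-\beta x})$.
Since $|\Hb''|\leq C\Hb'$, for $\delta$ small and $x_0$ large we obtain
\[
\Delta\psi_h-W'(\psi_h)\geq
e^{-\beta x}\Bigl(\tfrac12K\beta^2\Hb'(t)+W''(\Hb(t))-\beta^2-Ce^{-\beta x}\Bigr)>0
\quad\text{in }\Omega .
\]
Increase $x_0$ if necessary. On the upper edge $\psi_h<1-e^{-\beta x}\leq u$.
On the lower edge $\psi_h\leq-1+Ce^{-\omega x}-e^{-\beta x}\leq-1$. Finally
choose $h_*$ such that $\psi_h\leq-1$ on the edge $x=x_0$ for $h\geq h_*$. Both
$x_0$ and $h_*$ are independent of $\delta$.

The set $F=\{u<b,\ \psi_{h_*}>-b\}\cap\Omega$ is bounded. Indeed, its points
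satisfy $y\geq\delta x-C$, and $u\to1$ at infinity in that part of $\Omega$ by
(I3). For $h\geq h_*$, Lemma \ref{l.comparison} shows that $\psi_h\leq u$ in
$\Omega$ as soon as this holds on $F$. That is the case for $h$ large. If it
holds for some $h>h_*$, the strong maximum principle makes the inequality
strict on the compact set $\bar F$, so $h$ can be decreased. Therefore
$\psi_{h_*}\leq u$. Letting $\delta\to0$ gives
$u\geq\Hb(y-h_*)-e^{-\beta x}$ in $\Omega$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.asymp}]
Let $x_n\to\infty$. A subsequence of $u(x_n+x,y)$ converges in
$C^2_{\rm loc}$ to a stable entire solution. The limit has a zero, and by Lemma
\ref{l.strip} it does not change sign above or below the strip. By (I1) it is
$\pm\Hb(y-y_*)$ for some $y_*$. Hence, for $x$ large, $u$ has exactly one zero
on $S_x=\{x\}\times[-\omega x,\omega x]$. So only one end has direction $e_1$.

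To see that $y_*$ is independent of the subsequence, we use the identities of
\cite{Gui1}. The tensor
\[
T=\bigl(\tfrac12|\nabla u|^2+W(u)\bigr)\mathrm{Id}-\nabla u\otimes\nabla u
\]
is single-valued and divergence free on $\R^2_*$. By (I3),
$|T|\leq Ce^{-c|y|}$ in $\bar\Omega$. For a Killing field $X$, the flux
$\Phi_X(x)=\int_{S_x}T(X,e_1)\,dy$ therefore converges exponentially fast as
$x\to\infty$. Along our subsequence, $T$ converges to
$\Hb'(y-y_*)^2e_1\otimes e_1$. Thus $\Phi_{e_1}\to\sigma_0$ and
$\Phi_{e_2}\to0$, and hence also $x\Phi_{e_2}\to0$. For $X=(-y,x)$ we get
\[
\Phi_X(x_n)=-\int_{S_{x_n}}y\,T(e_1,e_1)\,dy+x_n\Phi_{e_2}(x_n)
\longrightarrow-\sigma_0y_* .
\]
This determines $y_*$ and proves \eqref{e.asymp}.

We have also shown that the flux of $TX$ through the $j$th end tends to
$\sigma_0X(p_j)\cdot\tau_j$. Between the ends $T$ is exponentially small. The
divergence theorem gives, for every $r>0$,
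\[
\sigma_0\sum_jX(p_j)\cdot\tau_j=\int_{\partial B_r}T(X,\partial_r).
\]
For $X=ip$ the integrand is $-\partial_\theta u\,\partial_ru=O(r^{m-1})$. For
constant $X$ and $m\geq3$ it is bounded. Letting $r\to0$ proves
\eqref{e.balance}.
\end{proof}

Theorem \ref{t.ends} follows from Propositions \ref{p.count} and \ref{p.asymp}.

\section{The Gauss map of a stable section}\label{s.gauss}

In this section and the next, $u$ is stable. We now determine the topology of
its nodal set. By Lemma \ref{l.courant}, both $\{V_e>0\}$ and $\{V_e<0\}$ are
connected, for every $e\in\mathbb S^1$.

\begin{lemma}\label{l.line}
Zero is a regular value of $V_e$, and $\{V_e=0\}$ is a single properly embedded
line. Moreover, $m\in\{1,3\}$.
\end{lemma}

\begin{proof}
Suppose that $V_e$ and $\nabla V_e$ vanish at $\zeta_0$. By \eqref{e.V1},
either $\zeta_0\neq0$ or $m\geq3$. So near $\zeta_0$ a positive multiple of
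$V_e$ solves the linearisation of \eqref{e.lift}. By \cite{HW}, $\zeta_0$ is
surrounded by at least four sectors in which the sign of $V_e$ alternates. Join
two positive sectors inside $\{V_e>0\}$. This gives a Jordan curve through
$\zeta_0$ which separates two negative sectors, contradicting the connectedness
of $\{V_e<0\}$.

Thus zero is a regular value, and \eqref{e.deriv} gives $m\leq3$. The zero set
is a properly embedded one-manifold whose complement has two components, so it
is connected. These components are exchanged by $\zeta\mapsto-\zeta$, so both
are unbounded and the zero set is not a circle.
\end{proof}

\begin{lemma}\label{l.nocrit}
The section $u$ has no critical point in $\R^2_*$.
\end{lemma}

\begin{proof}
Let $\gamma_e:\R\to\C$ parametrise $\{V_e=0\}$, with $\gamma_e(0)=0$ and
$\gamma_e'=i\nabla V_e/|\nabla V_e|$. Then $\gamma_e(s)$ is continuous in
$(e,s)$, and $\gamma_{-e}(s)=\gamma_e(-s)$.

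Suppose that $\nabla u(\zeta_0^2)=0$ with $\zeta_0\neq0$. Then $\zeta_0$ lies on
every $\gamma_e$, so $\zeta_0=\gamma_e(s(e))$ for a unique $s(e)\neq0$. For
$e'$ near $e$, the zero set of $V_{e'}$ near $\zeta_0$ is one short arc, by the
implicit function theorem. This arc contains both $\zeta_0$ and
$\gamma_{e'}(s(e))$. Hence $s$ is continuous on $\mathbb S^1$. But
$s(-e)=-s(e)$, so $s$ has a zero, a contradiction.
\end{proof}

\begin{proposition}\label{p.arcs}
The nodal set of $u$ consists of exactly $m$ disjoint smooth arcs from the
puncture to infinity. In particular $k=m$.
\end{proposition}

\begin{proof}
A bounded nodal domain of $\tu$ would contain an extremum, which Lemma
\ref{l.nocrit} excludes. So no nodal curve of $\tu$ is closed or returns to the
origin. The nodal set of $u$ therefore consists of $m$ arcs from the puncture
to infinity and of some curves with two ends each. Since $k\leq3$ by
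Proposition \ref{p.count}, we only need to exclude $m=1$, $k=3$.

In that case write $\nabla u=|\nabla u|e^{i\phi}$, with $\phi(r,\theta)$
continuous on $(0,\infty)\times\R$. By \eqref{e.deriv},
\begin{equation}\label{e.winding}
\phi(r,\theta+2\pi)=\phi(r,\theta)+\pi .
\end{equation}
Fix $t\in\R$ and let $e=ie^{it}$. The set $\{\phi\in t+\pi\Z\}$ is the preimage
of $\{\partial_eu=0\}$, which by Lemma \ref{l.line} is a single arc from the
puncture to infinity. The function $\phi$ is constant on each lift of this arc,
and by \eqref{e.winding} it takes different values on different lifts. So
$\{\phi=t\}$ is a single arc, running from $r=0$ to $r=\infty$.

Let $\phi_j$ be the limit of $\phi$ along $\theta=\vartheta_j(r)$, so that
$\phi_{j+3}=\phi_j+\pi$. Take $t\notin\{\phi_j:j\in\Z\}$. Far out, the arc
$\{\phi=t\}$ meets no end, so it stays between two consecutive ends. On the
other hand, if $\phi_j-t$ and $\phi_{j+1}-t$ have opposite signs, this arc has
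points with arbitrarily large $r$ between the $j$th and the $(j+1)$st end.
Hence the sequence $\phi_j-t$ changes sign only once. Since
$\phi_j\to\pm\infty$ as $j\to\pm\infty$, and $t$ is arbitrary, $\phi_j$ is
nondecreasing. Consequently
\[
0\leq\phi_{j+1}-\phi_j\leq\pi .
\]
Let $\alpha_j=\theta_{j+1}-\theta_j$, which lies in $(0,2\pi)$ by Proposition
\ref{p.asymp}. By \eqref{e.normal},
$\phi_{j+1}-\phi_j\equiv\alpha_j-\pi$ modulo $2\pi$. So $\alpha_j\geq\pi$ for
every $j$. This contradicts $\alpha_1+\alpha_2+\alpha_3=2\pi$.
\end{proof}

\section{Moving planes across a nodal arc}\label{s.planes}

In this section we identify the nodal set.

\begin{proposition}\label{p.straight}
The nodal set of a stable solution consists of $m$ straight rays from the
origin, making equal angles.
\end{proposition}

\begin{proof}
Let $\Gamma$ be one of the nodal arcs, together with the origin. Rotate so that
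its end has direction $e_1$ and is asymptotic to the line $y=y_*$. We shall
show that $\Gamma\subset\{y\leq y_*\}$. The reflected argument gives
$\Gamma\subset\{y\geq y_*\}$, so that $\Gamma$ is the positive $x$-axis.

If $m=1$, then \eqref{e.balance} gives $y_*=0$, and we set $\bu=|u|$. If $m=3$,
the arcs divide the plane into three domains. We set $\bu=|u|$ in the two
domains adjacent to $\Gamma$ and $\bu=-|u|$ in the third. In both cases $\bu$
is a continuous function on $\R^2$ and a smooth solution off $\Gamma$. Near
$\Gamma\setminus\{0\}$ it is the maximum of the two solutions $\pm u$. A point
is removable for bounded subsolutions, so $\bu$ is a subsolution on $\R^2$.

By \eqref{e.asymp},
\begin{equation}\label{e.end1}
\bu(x+s,y)\longrightarrow|\Hb(y-y_*)|\qquad\text{as }s\to+\infty ,
\end{equation}
locally uniformly, and locally in $C^1$ where $y\neq y_*$. If $m=1$, then
$\bu\to1$ as $\dist(\cdot,\Gamma)\to\infty$.

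If $m=3$, the second identity in \eqref{e.balance} shows that the three
directions make equal angles. The first then shows that the three asymptotic
lines pass through one point $(x_*,y_*)$. The two ends other than $\Gamma$ are
thus asymptotic to the zero set of
\[
\ell(x,y)=\tfrac{\sqrt3}2(x-x_*)+\tfrac12|y-y_*| .
\]
By \eqref{e.asymp} and (I3),
\begin{equation}\label{e.end23}
\bu(p)-\Hb(\ell(p))\longrightarrow0\qquad\text{as }\dist(p,\Gamma)\to\infty ,
\end{equation}
and the same holds for the gradients where $\ell$ stays bounded.

Suppose, for a contradiction, that $\lambda_1:=\sup_\Gamma y>y_*$. For
$\lambda\geq\lambda_1$ put
\[
\Pi_\lambda=\{y>\lambda\},\qquad p^\lambda=(x,2\lambda-y),\qquad
w_\lambda(p)=\bu(p)-\bu(p^\lambda).
\]
In $\Pi_\lambda$ the function $\bu$ is a solution and its reflection is a
subsolution. Call $p\in\Pi_\lambda$ \emph{$\lambda$-bad} if
\[
w_\lambda(p)<0,\qquad \bu(p)<b,\qquad \bu(p^\lambda)>-b .
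\]
By Lemma \ref{l.comparison}, $w_\lambda\geq0$ in $\Pi_\lambda$ whenever there
are no $\lambda$-bad points.

\begin{claim}\label{c.bad}
There is no sequence of $\lambda^{(n)}$-bad points $q_n$ with $|q_n|\to\infty$
and $\lambda^{(n)}\to\lambda\in[\lambda_1,+\infty]$.
\end{claim}

\begin{proof}[Proof of Claim \ref{c.bad}]
Write $q_n=(x_n,y_n)$ and let $q_n'$ be its reflection. We pass to subsequences
freely.

Suppose first that $\dist(q_n,\Gamma)$ is bounded. Then $x_n\to+\infty$, and
$y_n\to y\geq\lambda>y_*$ with $y$ finite. If $y>\lambda$, then \eqref{e.end1}
gives
\[
\bu(q_n)-\bu(q_n')\longrightarrow\Hb(y-y_*)-|\Hb(2\lambda-y-y_*)|>0 .
\]
If $y=\lambda$, then $\partial_y\bu\to\Hb'(\lambda-y_*)>0$ on the segment
$[q_n',q_n]$. In both cases $q_n$ is not bad for large $n$.

Suppose now that $\dist(q_n,\Gamma)\to\infty$. Since $\bu(q_n)<b$, we have
$m=3$ and $\ell(q_n)\leq C$. Since $\bu(q_n')>-b$, we have $\ell(q_n')\geq-C$.
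A direct computation gives
\begin{equation}\label{e.ell}
\ell(q_n)-\ell(q_n')=\min\{y_n-\lambda^{(n)},\ \lambda^{(n)}-y_*\}>0 .
\end{equation}
Thus both values of $\ell$ are bounded, and so $x_n\to-\infty$ and
$y_n\to+\infty$. Then \eqref{e.end23} applies at both points, and
$\bu(q_n)<\bu(q_n')$ forces \eqref{e.ell} to tend to zero. Hence
$y_n-\lambda^{(n)}\to0$. But on the segment $[q_n',q_n]$ we then have
$\partial_y\bu=\frac12\Hb'(\ell)+o(1)>0$, a contradiction.
\end{proof}

By the claim, $w_\lambda\geq0$ in $\Pi_\lambda$ for all large $\lambda$. Let
$\lambda_0\geq\lambda_1$ be the least number such that this holds for all
$\lambda\geq\lambda_0$. In $\Pi_{\lambda_0}$ we have
$\Delta w_{\lambda_0}\leq Cw_{\lambda_0}$, and $w_{\lambda_0}\not\equiv0$ by
\eqref{e.end1}. The strong maximum principle and Hopf's lemma give
\begin{equation}\label{e.hopf}
w_{\lambda_0}>0\ \text{ in }\Pi_{\lambda_0},\qquad
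\liminf_{t\downarrow0}\frac{w_{\lambda_0}(q+te_2)}t>0
\quad\text{for every }q\in\partial\Pi_{\lambda_0}.
\end{equation}

Suppose that $\lambda_0>\lambda_1$. Then $\bu$ is smooth near
$\partial\Pi_{\lambda_0}$, and $\partial_y\bu>0$ on this line. There are
$\lambda^{(n)}\uparrow\lambda_0$ and $\lambda^{(n)}$-bad points, which by the
claim subconverge to some $q\in\bar\Pi_{\lambda_0}$. Since
$w_{\lambda_0}(q)\leq0$, the point $q$ lies on the line. The mean value theorem
then gives $\partial_y\bu(q)\leq0$, a contradiction. Hence
$\lambda_0=\lambda_1$.

Since $\lambda_1>y_*$, the line $y=\lambda_1$ touches $\Gamma$ at some point
$q$. If $q\neq0$, then $\bu=|u|$ near $q$ and $u(q)=0$, so
\[
w_{\lambda_1}(q+te_2)=|u(q+te_2)|-|u(q-te_2)|=O(t^2).
\]
If $q=0$, then $y_*<0$, so $m=3$, and \eqref{e.order} gives
$w_{\lambda_1}(te_2)=O(t^{3/2})$. Both cases contradict \eqref{e.hopf}.
\end{proof}

\section{Stability of the triple junction}\label{s.stable}

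\begin{proposition}\label{p.U3}
The solution $U_3$ is stable.
\end{proposition}

\begin{proof}
Write $U=U_3$ and $\Pi=\{0<\theta<\pi\}$. We first show that
\begin{equation}\label{e.positive}
\partial_xU>0\quad\text{and}\quad\partial_yU>0\qquad\text{in }\Pi .
\end{equation}
The closed sector $0\leq\theta\leq2\pi/3$ contains $e_1$ and $e_2$, so both
derivatives are nonnegative there by Lemma \ref{l.models}(ii). In the sector
$2\pi/3<\theta<4\pi/3$, the positive solution is $-U$. By the same lemma, it is
nondecreasing in the direction $-e_1$, and nonincreasing in $y$ for $y>0$. Thus
both derivatives are nonnegative in all of $\Pi$. They solve the linearised
equation and do not vanish identically, so \eqref{e.positive} follows from the
strong maximum principle.

The function $U$ is odd about $\theta=0$ and even about $\theta=\pi$. Hence
$\partial_yU$ has zero normal derivative on $\{\theta=0\}$, and $\partial_xU$
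has zero normal derivative on $\{\theta=\pi\}$. By Hopf's lemma, each is
positive on the corresponding half-line.

Split a test section as $\varphi=\varphi^++\varphi^-$, where
$\varphi^\pm(r,\theta)=\frac12(\varphi(r,\theta)\pm\varphi(r,-\theta))$. Since
$W''(U)$ is even in $\theta$,
\[
Q(\varphi)=2Q_\Pi(\varphi^+)+2Q_\Pi(\varphi^-),
\]
where $Q_\Pi$ is the same integral taken over $\Pi$. The part $\varphi^-$
vanishes on $\{\theta=0\}$. By antiperiodicity, $\varphi^+$ vanishes on
$\{\theta=\pi\}$. By approximation in $H^1$, we may assume that they vanish
near these half-lines. Integration by parts then has no boundary terms and
gives
\[
Q_\Pi(\varphi^+)=\int_\Pi(\partial_yU)^2
\Bigl|\nabla\frac{\varphi^+}{\partial_yU}\Bigr|^2,\qquad
Q_\Pi(\varphi^-)=\int_\Pi(\partial_xU)^2
\Bigl|\nabla\frac{\varphi^-}{\partial_xU}\Bigr|^2 .
\]
Both are nonnegative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
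The solution $U_1$ is stable by \cite[Theorem B]{BPG}; see also Lemma
\ref{l.models}(iii). The solution $U_3$ is stable by Proposition \ref{p.U3}.
Conversely, let $u$ be stable. By Lemma \ref{l.line} and Proposition
\ref{p.straight}, its nodal set consists of $m\in\{1,3\}$ rays making equal
angles. Since $\nabla u\neq0$, the sign of $u$ changes across each ray. By
Lemma \ref{l.models}(i), $u$ is a rotation of $U_m$.
\end{proof}

\section{Nodal sets near a boundary point}\label{s.boundary}

In this section we prove the two results about \eqref{e.ACeps}. We dilate by
$R=\ve^{-1}$, so that the equation becomes \eqref{e.AC} on
$B_R\setminus\{0\}$.

\begin{proof}[Proof of Theorem \ref{t.failure}]
Let $\tilde U$ and $V$ be the lifts of $U_3$ and $\partial_yU_3$ to the disc
$D=\{|\zeta|<\sqrt R\}$. By \eqref{e.order} and \eqref{e.deriv}, for some
$a>0$,
\[
\tilde U=a\im\zeta^3+O(|\zeta|^4),\qquad
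V=\tfrac32a\im(i\zeta)+O(|\zeta|^2).
\]
The solution $U_3$ is strictly stable in $B_R$. Otherwise a first
eigenfunction, extended by zero, would be a null vector of the nonnegative form
$Q$. It would then solve the linearised equation on $\R^2_*$, contradicting
unique continuation.

The implicit function theorem in the odd functions of $C^{2,1/2}(\bar D)$ now
gives, for small $t>0$, solutions $\tu_t$ of \eqref{e.lift} with boundary values
$\tilde U+tV$. Since $V$ solves the linearised equation,
\[
\tu_t=\tilde U+tV+O(t^2)\qquad\text{in }C^2(\bar D).
\]
For small $t$ the corresponding sections are strictly stable and satisfy
$|u_t|<1$. By (I3), the energy of $U_3$ in $B_R$ is at most $C(W)R$, which
gives the energy bound.

As $t\to0$,
\begin{equation}\label{e.cubic}
t^{-3/2}\tu_t(\sqrt t\,\xi)\longrightarrow aP(\xi),\qquad
P(\xi)=\im\bigl(\xi^3+\tfrac32i\xi\bigr),
\end{equation}
in $C^2_{\rm loc}(\C)$. The critical points of $P$ are
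$\pm e^{-i\pi/4}/\sqrt2$, where $P=\pm1/2$. So zero is a regular value of $P$.
In a fixed small disc we have $|\nabla\tu_t|\geq c|\zeta|^2-Ct$, which is
positive for $|\zeta|\geq K\sqrt t$ if $K$ is large. Outside that disc,
$\nabla\tilde U\neq0$ on the nodal rays, by Hopf's lemma. Together with
\eqref{e.cubic}, this shows that zero is a regular value of $\tu_t$ on $\bar D$
for small $t$. This proves (i), and shows that exactly one nodal arc issues
from the puncture.

The nodal curve of $P$ through $0$ is tangent there to the imaginary axis. Its
image under $\xi\mapsto\xi^2$ therefore leaves the origin in the direction
$-e_1$. Since $P$ is harmonic, the curve is unbounded, and its tangent at
infinity lies in $\{\im\xi^3=0\}$. The tangent of its image thus tends to one
of $1$, $e^{2\pi i/3}$, $e^{-2\pi i/3}$. Each makes an angle of at least $\pi/3$
with $-e_1$. By \eqref{e.cubic}, the nodal arc of $u_t$ turns by at least
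$\pi/4$ along an initial piece of length $O(t)$. Taking $t$ small proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.limit}]
The lifts of the dilated solutions are bounded solutions of \eqref{e.lift}.
They subconverge in $C^\infty_{\rm loc}(\C)$ to the lift of a stable solution.
By Theorem \ref{t.main}, after a rotation this is $U_m$ with $m\in\{1,3\}$.

Let $R_n=\ve_n^{-1}$ and fix $L$ large. By (I2), applied in $B_{|p|/8}(p)$, the
estimates \eqref{e.convex} hold in the annulus $L\leq|p|\leq7R_n/8$, with $C$
depending only on $W$. Measure arc length from the point nearest to the origin.
Every nodal arc in this annulus then has total curvature at most
\begin{equation}\label{e.total}
C\int_\R(L^2+s^2/2)^{-4/7}\,ds\leq CL^{-1/7}.
\end{equation}
For $n$ large the nodal set crosses $\partial B_L$ at exactly $m$ points, where
its position and tangent converge to those of the rays of $U_m$. By
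\eqref{e.total}, the tangents of the $m$ outgoing arcs stay within
$CL^{-1/7}+o(1)$ of the directions of these rays.

If $m=1$, zero is a regular value of the lift of $U_1$. So the nodal set in
$B_L$ is a single arc converging in $C^1$ to a radius. Letting $n\to\infty$ and
then $L\to\infty$ proves (i).

Let $m=3$, and suppose that another nodal arc in the annulus has distance
$d\in(L,R_n/4]$ from the origin. A straight line at distance $d$ from the origin
crosses one of the three rays within $\bar B_{2d}$, at an angle of at least
$\pi/6$. By \eqref{e.total}, for $L$ and $n$ large our arc would cross one of
the three outgoing arcs in $B_{3d}$, which is impossible. This proves (ii).
\end{proof}

\appendix
\section{The model solutions}\label{s.models}

We recall the standard construction in a sector; compare \cite{DFP,ACM,BPG}.
Let $m$ be odd and $\Sigma_m=\{0<\theta<2\pi/m\}$.

\begin{lemma}\label{l.models}
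\begin{enumerate}[(i)]
\item There is a unique solution $w$ of $\Delta w=W'(w)$ in $\Sigma_m$ with
$0<w<1$ which vanishes continuously on $\partial\Sigma_m$. By odd reflection it
extends to a solution $U_m$ on $\R^2_*$.
\item For $m=3$, $w$ is nondecreasing in every direction $e\in\bar\Sigma_3$.
Along lines perpendicular to the bisector, it is nonincreasing in the distance
from the bisector.
\item $U_1$ is stable.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $g(s)=-W'(s)/s$. By \eqref{e.W} and \cite{BO}, for $R$ large the
Dirichlet problem in $\Sigma_m\cap B_R$ has a unique solution $w_R$ with
$0<w_R<1$, and $w_R$ lies below every solution with values in $(0,1)$ on a
larger domain. So $w_R$ increases to a solution $w$. It is symmetric about the
bisector, and it is the least positive solution in $\Sigma_m$. Odd reflection
gives $U_m(r,\theta+2\pi/m)=-U_m(r,\theta)$, so $U_m$ is a section. It tends to
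zero at the vertex by \eqref{e.order}.

Let $v\geq w$ be another solution as in (i). By \eqref{e.order}, Green's formula
has no contribution from the vertex, and it gives
\[
0\leq\int_{\Sigma_m\cap B_R}vw\,\bigl(g(w)-g(v)\bigr)
=\int_{\Sigma_m\cap\partial B_R}(w\,\partial_rv-v\,\partial_rw).
\]
By (I3) the right side is bounded in $R$. The integrand on the left is thus
integrable, and being uniformly continuous it tends to zero at infinity. Limits
of translates of $v$ and $w$ along an edge are positive in a half-plane, by
(I3), and therefore coincide. Hence $v-w\to0$ in $C^1$ at infinity. By (I3)
again, the right side tends to zero, and so $v=w$.

(ii) For $e\in\bar\Sigma_3$, the translate $w(\cdot+e)$ is a positive solution
in $\Sigma_3$, so it lies above $w$. The domain $\Sigma_3\cap B_R$ is convex
and symmetric about the bisector. The second assertion therefore holds for
$w_R$ by \cite{BN}, and it passes to the limit.

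(iii) By reflection in the angle $\theta$, the method of \cite{BN} shows that
$w_R$ is nondecreasing in $\theta$ on $\Pi=\{0<\theta<\pi\}$. So
$\partial_\theta U_1$ is a positive solution of the linearised equation in
$\Pi$, with zero normal derivative on $\{\theta=0\}$. Since $g$ is decreasing,
$\Delta U_1\leq W''(U_1)U_1$ in $\Pi$. So $U_1$ is a positive supersolution of
the linearised equation, with zero normal derivative on $\{\theta=\pi\}$. The
decomposition in the proof of Proposition \ref{p.U3}, with
$\partial_\theta U_1$ and $U_1$ in place of $\partial_yU$ and $\partial_xU$,
gives $Q\geq0$.
\end{proof}

\end{document}
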